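\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\im}{{\rm i}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fh}{\mathfrak h}
\newcommand{\sH}{\mathsf H}
\newcommand{\sP}{\mathsf P}
\newcommand{\bu}{\mathbf u}
\newcommand{\oD}{\omega\cdot D}
\newcommand{\diag}{{\rm diag}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\jap}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
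\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{KAM tori for the nonlinear Schr\"odinger equation with an anharmonic potential in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nonlinear Schr\"odinger equation on $\R^d$, $d\geq2$, with a potential which is the sum of a radial function growing like $|x|^{2l}$, $l>1$, and of an arbitrary Schwartz function. Under a nonresonance and a twist condition, most small linear motions on a given finite set of modes continue to smooth, linearly stable quasiperiodic solutions. There are no external parameters and no conditions on the differences of the normal frequencies. For almost every potential both conditions hold for all finite sets of modes. For the quasiperiodically forced equation we obtain quasiperiodic solutions for every potential in the class.
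\end{abstract}

\section{Introduction}

In this paper we construct invariant tori for the equation
\begin{align}
\label{nls}
\im\dot\psi&=H\psi+f(|\psi|^2)\psi\ ,\quad x\in\R^d\ ,\quad d\geq2\ ,\\
\label{H}
H&=H_0+q(x)\ ,\quad H_0=-\Delta+V(|x|)\ .
\end{align}
Here $V\simeq|x|^{2l}$ at infinity, with $l>1$, and $q$ is a Schwartz function which need not be small or symmetric. An example is the Gross--Pitaevskii equation in a quartic trap,
\begin{equation}
\label{GP}
\im\dot\psi=-\Delta\psi+(|x|^4+q(x))\psi\pm|\psi|^2\psi\ ,\quad x\in\R^3\ .
\end{equation}
We prove that, for almost every $q$ and every finite set of eigenfunctions of $H$, the equation has a Cantor family of linearly stable quasiperiodic solutions close to those modes. The family has density one at zero amplitude. This is the analogue, for anharmonic traps in any dimension, of the theorem of Kuksin and P\"oschel \cite{KP96} for an interval.

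Our starting point is the work of Bambusi \cite{B1,B2} on the reducibility of the one dimensional linear equation with such potentials. There, KAM theory for nonlinear equations is indicated as a purpose of the linear theory, and the case of higher dimension is left open.

KAM theorems for confining potentials on the line are in \cite{K93,GT11}. In higher dimension, quasiperiodic solutions have been constructed on tori \cite{Bo98,Bo05,EK10,BB13,PP15,W16,BB20}, on compact Lie groups and homogeneous spaces \cite{BCP15}, and for the harmonic oscillator \cite{G14,LQS24}. These works rely on an explicit unperturbed spectrum. For anharmonic oscillators in the plane one has spectral asymptotics \cite{BLR22} and subpolynomial bounds on the growth of Sobolev norms for linear equations \cite{BL22}. We know of no published construction of KAM tori for \eqref{nls} with $l>1$ and $d\geq2$.

There are three obstacles. The eigenvalues of $H$ become dense at infinity and are not known explicitly. Multiplication by a smooth function couples eigenfunctions whose quantum numbers differ by a power of the energy. Finally, for an autonomous equation without parameters, the linearized operator is not monotone in the frequencies.

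The proof does not reduce the linearized equation to constant coefficients. Together with the torus, we construct an operator which splits that equation into a finite dimensional part and two parts with unitary flow. The unitary parts are monotone in the frequencies. We show that their flows spread slowly in the Fourier index $k$ dual to the angles, and then we invert their generators by time averaging. At high energy, slow spreading holds because the perturbation is localized in space, so that resonant chains lie on straight lines in the variables ($k$, angular momentum). At low energy it follows from an induction on scales which only uses the Diophantine property of the frequency.

Several ingredients come from earlier work. We use the Lyapunov--Schmidt scheme of \cite{CW93} and approximate inverses as in \cite{Z75}. Chains of singular sites, and the use of the Diophantine condition to count bad sites, are due to Bourgain \cite{Bo98,Bo05}; see also \cite{BB13}. Multiscale analysis goes back to \cite{FS83}. The idea of splitting the linearized operator in order to recover monotonicity appears in \cite{BB20}, where finitely many modes are separated from the others. The Cantor set is defined through the final solution, as in \cite{BCP15}.

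\section{Statement of the Main Result}

Fix $d\geq2$ and a real number $l>1$. The potential $V\in C^\infty(\R^d)$ is real and radial, and
\begin{equation}
\label{V}
\lim_{r\to\infty}r^{m-2l}\,\partial_r^m\big(V(r)-r^{2l}\big)=0\ ,\quad\forall m\geq0\ .
\end{equation}
Examples are $\jap x^{2l}$, with $\jap x=\sqrt{1+|x|^2}$, and the monic polynomials in $|x|^2$ of degree at least two. The function $q$ is real and belongs to the Schwartz space $\cS$. The nonlinearity $f$ is a real polynomial with $f(0)=0$. Adding a constant to $V$ only multiplies the solutions of \eqref{nls} by a phase, so we assume $V\geq1$ and $V+q\geq1$.

Let $\varphi_j$, $j\geq1$, be a real orthonormal basis of eigenfunctions of $H$, {\it in any order}, and let $\lambda_j$ be the eigenvalues. Comparison with the harmonic oscillator gives
\begin{equation}
\label{weyl}
\#\{j:\lambda_j\leq E\}\leq CE^d\ .
\end{equation}
We excite the modes $1,\dots,n$ and put $\bar\omega=(\lambda_1,\dots,\lambda_n)$. On $\R^n$ we use the maximum norm, and we write $\jap k=1+|k|$ for $k\in\Z^n$. The assumptions are the following.

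\begin{itemize}
\item[(NR)] There exist $\gamma\in(0,1)$ and $\tau_0>0$ such that, for all $k\in\Z^n$ and $j,j'>n$, the numbers
$$
|\bar\omega\cdot k|\ \ (k\neq0)\ ,\qquad|\bar\omega\cdot k-\lambda_j|\ ,\qquad|\bar\omega\cdot k-\lambda_j-\lambda_{j'}|
$$
are at least $\gamma\jap k^{-\tau_0}$.
\item[(T)] The matrix $\cM_{ij}=f'(0)(2-\delta_{ij})\int\varphi_i^2\varphi_j^2\,dx$, $1\leq i,j\leq n$, is invertible.
\end{itemize}

Let $\fh\subset L^2(\R^d)$ be the orthogonal complement of $\varphi_1,\dots,\varphi_n$. The linearization of \eqref{nls} is a system for the pair $(\delta\psi,\delta\bar\psi)$ in the space
$$
L^2\oplus L^2=\fh_0\oplus\fh_+\oplus\fh_-\ ,\qquad\fh_+=\fh\oplus0\ ,\quad\fh_-=0\oplus\fh\ ,\quad\dim\fh_0=2n\ .
$$

\begin{theorem}
\label{main}
Assume {\rm(NR)} and {\rm(T)}. Then there is a Borel set $\cC\subset(0,1)^n$ with the following property. For every $\xi\in\cC$ there exist a Diophantine vector $\omega\in\R^n$ and a function $\Psi\in C^\infty(\T^n;\cS)$ such that $\psi(t)=\Psi(\theta-\omega t)$ solves \eqref{nls} for all $\theta\in\T^n$. Moreover:
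\begin{itemize}
\item[1.] $\displaystyle\lim_{\epsilon\to0}\epsilon^{-n}\,|\cC\cap(0,\epsilon)^n|=1$.
\item[2.] $|\omega-\bar\omega-\cM\xi|\leq|\xi|^{3/2}$ and $\sup_\theta\big\|\Psi(\theta)-\sum_{i=1}^n\sqrt{\xi_i}\,e^{\im\theta_i}\varphi_i\big\|_{L^2}\leq|\xi|$.
\item[3.] There is a smooth family $\Phi(\theta)$ of bounded invertible operators on $L^2\oplus L^2$ such that the substitution $(\delta\psi,\delta\bar\psi)=\Phi(\theta-\omega t)y$ turns the linearized equation into
$$
\im\dot y_0=B_0y_0\ ,\qquad\im\dot y_\pm=\pm A_\pm(\theta-\omega t)y_\pm\ .
$$
The matrix $B_0$ is constant, $B_0^2=0$, and the operators $A_\pm(\theta)$ are selfadjoint. In particular the $L^2$ norms of the normal components $y_\pm$ are conserved.
\end{itemize}
\end{theorem}

The assumptions hold for almost every potential, in the following sense. Let $q_0,q_1,\dots$ be real Schwartz functions such that $\sum q_m$ converges absolutely in $\cS$ and $q_1,q_2,\dots$ span a dense subspace. Put
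\begin{equation}
\label{random}
q=q_0+\sum_{m\geq1}\varsigma_mq_m\ ,
\end{equation}
where the $\varsigma_m$ are independent and uniformly distributed in $[-1,1]$. Normalize $V$ so that $V+q\geq1$ for all $\varsigma$.

\begin{corollary}
\label{generic}
Assume $f'(0)\neq0$. Almost surely the spectrum of $H$ is simple, and the conclusions of Theorem \ref{main} hold for every $n$ and every choice of $n$ eigenfunctions.
\end{corollary}

The corollary is proved in Appendix \ref{gen}. When the frequencies come from a forcing, no assumption on $q$ is needed.

\begin{theorem}
\label{forced}
Let $q\in\cS$ be any real function. Let $g_0(x,\theta)$ and $g_1(x,\theta)$ be trigonometric polynomials in $\theta\in\T^n$ with coefficients in $\cS$, with $g_1$ real valued. For all $\omega\in[1,2]^n$ outside a set whose measure tends to zero with $\epsilon$, the equation
$$
\im\dot\psi=H\psi+\epsilon\big(g_0(x,\omega t)+g_1(x,\omega t)\psi+f(|\psi|^2)\psi\big)
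$$
has a solution $\Psi(\omega t)$ with $\Psi\in C^\infty(\T^n;\cS)$. The solutions of the equation linearized there are bounded in $L^2$.
\end{theorem}

\begin{remark}
Condition {\rm(NR)} does not involve the differences $\lambda_j-\lambda_{j'}$ of normal eigenvalues. These eigenvalues may be multiple or arbitrarily close to each other.
\end{remark}

\begin{remark}
We do not claim that $A_\pm$ can be made independent of $\theta$. Nor do we verify {\rm(NR)} for any explicit potential. Theorem \ref{forced} does apply to explicit operators, such as $-\Delta+|x|^4+1$. The symmetry of $V$ is used only through Lemma \ref{barrier}.
\end{remark}

\section{Proof of Theorem \ref{main}}

Fix $\kappa\in(0,1)$ and put
$$
\iota=\frac1{4\tau_0+8}\ ,\qquad k_*=\epsilon^{-2\iota}\ ,\qquad\tau=\tau_0+2n+2d+\frac{n+1}{2\iota}\ .
$$
The proof involves further large constants, chosen in this order: an integer $s$, then $a$ and $C_1$, then $b$. The parameter $\epsilon>0$ is taken small last. We write $A\lesssim B$ if $A\leq CB$ with $C$ independent of $\epsilon$, of the parameter $p$ below and of all scales.

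\subsection{The equations}

Let $\cH^s=D(H^s)$. Its norm is equivalent to $\|u\|_{H^{2s}}+\|\jap x^{2ls}u\|_{L^2}$, see \cite{YZ04}. Hence these norms define the topology of $\cS$, and $\cH^s$ is an algebra for large $s$.

For a function $g=\sum_kg_ke^{\im k\cdot\theta}$ with values in a Banach space we put $|g|_r=\sum_k\jap k^r\|g_k\|$. We say that $g$ has degree $N$ if $g_k=0$ for $|k|>N$. For Hilbert space valued functions, $\|g\|$ is the $L^2(\T^n)$ norm. We denote by $\pi_k$, $\pi_{\leq\rho}$ and $\pi_{>\rho}$ the projections on the corresponding Fourier modes, and we put $D=-\im\partial_\theta$.

We look for $\Psi=\sqrt\epsilon\,u$, with
$$
u=\sum_{i=1}^n\alpha_ie^{\im\theta_i}\varphi_i+v\ ,\qquad v=\Pi v\ ,\qquad\omega=\bar\omega+\epsilon\beta\ .
$$
Here $1-\Pi$ is the orthogonal projection on the span of the functions $e^{\im\theta_i}\varphi_i$. The parameter $p=(\alpha,\beta)$ varies in $\mathcal P=[\kappa,1]^n\times\{|\beta|\leq\|\cM\|+1\}$. The equation to solve is
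\begin{equation}
\label{E}
\cE:=(H-\oD)u+f(\epsilon|u|^2)u=0\ .
\end{equation}
We take the Fourier coefficients of $v$ real valued; then those of $\cE$ are real valued too.

If $\delta\cE$ is the variation of $\cE$ caused by a variation $h$ of $u$, then $(\delta\cE,-\overline{\delta\cE})=K(h,\bar h)$, where
$$
K=J(H+W)-\oD\ ,\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad W=\begin{pmatrix}w_1&w_2\\\bar w_2&w_1\end{pmatrix},
$$
with $w_1=f(\epsilon|u|^2)+\epsilon f'(\epsilon|u|^2)|u|^2$ and $w_2=\epsilon f'(\epsilon|u|^2)u^2$.

Let $\Gamma(\theta)$ multiply $(\varphi_i,0)$ by $e^{\im\theta_i}$ and $(0,\varphi_i)$ by $e^{-\im\theta_i}$, for $i\leq n$, and be the identity on $\fh_\pm$. Let $\hat\beta$ multiply both these vectors by $\beta_i$ and vanish on $\fh_\pm$. With $\Lambda=\diag(0,H,-H)$ on $\fh_0\oplus\fh_+\oplus\fh_-$, one has
$$
\widetilde K:=\Gamma^{-1}K\Gamma=\Lambda+\widetilde W-\oD\ ,\qquad\widetilde W=J(\Gamma^{-1}W\Gamma-\epsilon\hat\beta)\ .
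$$

Let $\mathfrak A$ be the Banach $*$-algebra of the bounded operators $X$ which preserve $D(\Lambda)$ and have $\|X\|+\|[\Lambda,X]\|<\infty$. Our unknown is $z=(v,X,B)$, where
\begin{itemize}
\item $v=\Pi v$ has real valued coefficients in $\cH^{s+1}$;
\item $X$ has coefficients in $\mathfrak A$;
\item $B=\diag(B_0,B_+(\theta),B_-(\theta))$ has bounded coefficients, and $B_0$ is constant.
\end{itemize}
We will solve $F(p,z)=0$, where $F=(F^{(1)},F^{(2)})$ is given by
\begin{equation}
\label{F}
F^{(1)}=\Pi\cE\ ,\qquad F^{(2)}=[\Lambda,X]-(\oD X)+\widetilde W(1+X)-(1+X)B\ .
\end{equation}
The coefficients of $F^{(1)}$ are measured in $\cH^s$, and those of $F^{(2)}$ in the operator norm. With $U=1+X$, the meaning of the second component is
\begin{equation}
\label{F2}
\widetilde KU=U(\Lambda+B-\oD)+F^{(2)}\ .
\end{equation}

Apart from the linear terms containing $\oD$, the map $F$ is a continuous real polynomial in $(p,z)$ for each norm $|\cdot|_r$, uniformly in $\epsilon$. It sends functions of degree $N\geq1$ to functions of degree $C_0N$, for some $C_0\geq2$. Both $F(p,0)$ and $\partial_pF(p,0)$ are $O(\epsilon)$. We write $F'=\partial_zF$.

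\subsection{The iteration}

\begin{definition}
The pair $(p,z)$ is $N$-regular if there is a linear map $G$, from functions of degree $N$ to functions of degree $C_1N$, such that
$$
|Gg|_0\leq N^a|g|_0\ ,\qquad|F'(p,z)Gg-g|_0\leq N^{-1}|g|_0\ .
$$
\end{definition}

Put $N_0=\epsilon^{-\iota/(3a+b+7)}$ and $N_m=(C_0C_1)^mN_0$. The next lemma produces a convergent sequence for {\it all} parameters. Which of them give a solution will be decided afterwards.

\begin{lemma}
\label{newton}
Let $a,b,C_1\geq2$ and let $\epsilon$ be small. There are smooth maps $p\mapsto z_m(p)$ of degree $N_m/C_0$, with $z_0=0$, such that
\begin{equation}
\label{incr}
|z_{m+1}-z_m|_0+|\partial_p(z_{m+1}-z_m)|_0\leq\epsilon^{1-\iota}N_m^{-b}\ .
\end{equation}
As $m\to\infty$, the left hand side decays faster than any power of $N_m$.

Put $F_m(p)=F(p,z_m(p))$. If $p\in\mathcal P$ and $(p,z_i(p))$ is $N_i$-regular for all $i<m$, then
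\begin{equation}
\label{err}
|F_m(p)|_0+|\partial_pF_m(p)|_0\leq N_m^{-b}\ .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal G_m\subset\mathcal P$ be the set of the parameters in the last statement, and let $\mathcal O_m$ be its neighborhood of radius $\delta_m=N_m^{-a-3}$. Let $e_m$ and $e_m'$ be the suprema of $|F_m|_0$ and $|\partial_pF_m|_0$ on $\mathcal O_m$. Then $e_0+e_0'\lesssim\epsilon$.

Given $z_m$, write $N=N_m$. Choose smooth functions $\phi_i\geq0$, supported in open balls of radius $\delta_m$ centered at points $p_i\in\mathcal G_{m+1}$, such that
$$
\sum\phi_i\leq1\ ,\qquad\sum\phi_i=1\ \text{on }\mathcal O_{m+1}\ ,\qquad\sum|\nabla\phi_i|\lesssim\delta_m^{-1}\ .
$$
Let $G_i$ be the map given by regularity at $p_i$. Put $G=\sum\phi_iG_i$, $h=-GF_m$ and $z_{m+1}=z_m+h$. Since $G$ is supported in $\mathcal O_m$, for all $p$ we have
$$
|h|_0\leq N^ae_m\ ,\qquad|\partial_ph|_0\lesssim N^ae_m'+N^{2a+3}e_m\ .
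$$

On functions of degree $C_1N$, the operator $F'(p,z_m(p))$ and its derivative in $p$ are $O(N)$. Hence $\|1-F'G\|\leq2/N$ and $\|\partial_p(F'G)\|\lesssim N^{2a+4}$ on $\mathcal O_{m+1}$. Now $F_{m+1}$ is the sum of $(1-F'G)F_m$ and of terms at least quadratic in $h$. So, as long as $e_m\leq N^{-2a-2}$,
$$
e_{m+1}\leq\frac3Ne_m\ ,\qquad e_{m+1}'\leq\frac3Ne_m'+N^{2a+5}e_m\ .
$$
By induction, $e_m$, $e_m'$ and the left hand side of \eqref{incr} are
$$
\lesssim\epsilon N_m^{3a+6}\prod_{i<m}\frac3{N_i}\leq\epsilon N_0^{3a+6+b}N_m^{-b}=N_0^{-1}\epsilon^{1-\iota}N_m^{-b}\ .
$$
The same bound keeps $e_m\leq N_m^{-2a-2}$, and the product decays faster than any power of $N_m$.
\end{proof}

\subsection{The splitting and the Cantor set}

From now on $(v,X,B)$ denotes $z_\infty=\lim z_m$, and $u,W,K$ refer to it. We put $F_\infty(p)=F(p,z_\infty(p))$. By \eqref{incr},
\begin{equation}
\label{zinf}
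|z_\infty|_{b-1}+|\partial_pz_\infty|_{b-1}\lesssim\epsilon^{1-\iota}\ .
\end{equation}

Let $\mathsf g_\pm$ be the diagonal block of $\pm U^*JU$ on $\fh_\pm$. It is selfadjoint and close to the identity in $\mathfrak A$. Put
$$
S=\diag(1,\mathsf g_+^{-1/2},\mathsf g_-^{-1/2})\ ,\qquad\Phi=\Gamma US\ .
$$
Define bounded operators $C_\pm(\theta)$ by
$$
S^{-1}(\Lambda+B-\oD)S=\diag(B_0,H+C_+,-H-C_-)-\oD\ .
$$
The operator $S^*U^*J\widetilde KUS$ is symmetric. By \eqref{F2}, its blocks on $\fh_\pm$ equal $H+C_\pm\mp\oD$ up to $O(|F_\infty|_0)$. Therefore $|C_\pm-C_\pm^*|_0\lesssim|F_\infty|_0$. Setting
$$
A_\pm=H+\tfrac12(C_\pm+C_\pm^*)\ ,\qquad\cK=\diag(B_0,A_+,-A_-)-\oD\ ,
$$
we obtain
\begin{equation}
\label{conj}
K\Phi=\Phi\cK+\mathcal R\ ,\qquad|\mathcal R|_0\lesssim|F_\infty|_0\ .
\end{equation}

We will have to invert the three selfadjoint operators
$$
L_1=A_+-\oD\ ,\qquad L_2=\bar A_--\oD\ ,\qquad L_3=A_+\otimes1+1\otimes\bar A_--\oD\ ,
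$$
where the bar denotes complex conjugation. The blocks of $\cK$ on $\fh_+$ and $\fh_-$ are $L_1$ and $-\bar L_2$. If $\fh\otimes\fh$ is identified with the Hilbert--Schmidt operators, then $L_3Y=A_+Y+YA_--\oD Y$. Each $L_i$ has the form
\begin{equation}
\label{L}
L=\sH+\sP(\theta)-\oD\ ,\qquad|\sP|_{b-2}+|\partial_p\sP|_0\lesssim\epsilon^{1-\iota}\ ,
\end{equation}
with $\sH=H$ or $\sH=H\otimes1+1\otimes H$, and with $\sP$ bounded and selfadjoint.

Write $\alpha^2=(\alpha_1^2,\dots,\alpha_n^2)$. By \eqref{zinf}, the $n$ real equations $(1-\Pi)\cE=0$ read
$$
\beta=\cM\alpha^2+O(\epsilon^{1-\iota})\ ,
$$
where the remainder is estimated in $C^1(\mathcal P)$. They have a $C^1$ solution $\beta(\alpha)$. By (T), the resulting frequency satisfies
\begin{equation}
\label{bilip}
\epsilon|\alpha-\alpha'|\lesssim|\omega(\alpha)-\omega(\alpha')|\lesssim\epsilon|\alpha-\alpha'|\ .
\end{equation}

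\begin{definition}
\label{cantor}
$\cC_\epsilon$ is the closed set of the $\alpha\in[\kappa,1]^n$ such that the following holds at $p=(\alpha,\beta(\alpha))$ for every $|k|>k_*$. One has $|\omega\cdot k|\geq|k|^{-\tau}$, and the compressions of $L_1,L_2,L_3$ to the modes $\{k':|k'-k|\leq|k|/2\}$ have no eigenvalue of modulus less than $|k|^{-\tau}$.
\end{definition}

Since $\epsilon k_*^{\tau_0+1}\leq\epsilon^{1/2}$, condition (NR) remains true for $|k|\leq k_*$ with $\omega$ and $\gamma/2$ in place of $\bar\omega$ and $\gamma$. In particular, on $\cC_\epsilon$,
\begin{equation}
\label{dio}
|\omega\cdot k|\geq\tfrac\gamma2\jap k^{-\tau}\ ,\quad\forall k\neq0\ .
\end{equation}

\begin{lemma}
\label{measure}
One has $|[\kappa,1]^n\setminus\cC_\epsilon|\lesssim\epsilon$.
\end{lemma}

\begin{proof}
Fix $|k|>k_*$ and an index $i$ with $|k_i|=|k|$, say $k_i>0$. Consider two values of $\omega(\alpha)$ which differ only in the $i$-th coordinate, by $t>0$. By \eqref{L} and \eqref{bilip}, in passing from the smaller to the larger one, each compression decreases as a quadratic form by at least $t(|k|/2-C\epsilon^{-\iota})\geq t$. By the min-max principle, the same holds for each of its ordered eigenvalues.

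By \eqref{weyl}, only the first $O(|k|^{n+2d})$ eigenvalues can be smaller than $1$. Thus on each line in the $i$-th direction we remove a set of measure $O(|k|^{n+2d-\tau})$. The same bound holds for the condition on $\omega\cdot k$. The measure of all the removed frequencies is $\lesssim k_*^{2n+2d-\tau}\leq\epsilon^{n+1}$, and \eqref{bilip} gives the result.
\end{proof}

\subsection{Main lemmas}

The lemmas of this subsection are proved in Sect. \ref{proofs}. In all of them we assume that $\alpha\in\cC_\epsilon$, $p=(\alpha,\beta(\alpha))$, $N\geq N_0$ and
\begin{equation}
\label{hyp}
|F_\infty(p)|_1+|\partial_pF_\infty(p)|_0\lesssim N^{2-b}\ .
\end{equation}
We write $\zeta=\sigma+\im\eta$ for the spectral parameter.

The first lemma says that, at high energy, solutions of $(K-\zeta)\psi=0$ can be cut off in Fourier space with a very small error.

\begin{lemma}
\label{barrier}
There is $\delta=\delta(l,\tau)>0$ such that the following holds for every $M$, if $s$ and $b$ are large enough. Let $E=|\sigma|$ be large and $|\eta|\geq E^{-M}$. Then there is an orthogonal projection $\Xi$, commuting with $JH_0$ and $D$, such that $\pi_{\leq E^\delta}\leq\Xi\leq\pi_{\leq E^{2/3}}$ and
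$$
\|[K,\Xi]\psi\|\lesssim E^{-M}\|\psi\|+|\eta|^{-1}\|\pi_{>E^\delta}(K-\zeta)\psi\|\ ,\quad\forall\psi\in D(K)\ .
$$
\end{lemma}

From it we deduce decay of the resolvent, first at high and then at low energy.

\begin{lemma}
\label{green}
Let $L=L_1$ or $L_2$, let $M$ be large, and let $s$ and $b$ be large enough in terms of $M$.
\begin{itemize}
\item[(i)] If $E=|\sigma|$ is large, $E\leq N^4$ and $|\eta|\geq E^{-M}$, then $\|\pi_{>E^{3/4}}(L-\zeta)^{-1}\pi_0\|\leq E^{-M}$.
\item[(ii)] If $1\leq\rho\leq N^2$, $|\sigma|\leq\rho$ and $|\eta|=\rho^{-M}$, then $\|\pi_{>\rho}(L-\zeta)^{-1}\pi_0\|\leq\rho^{-M}$.
\end{itemize}
\end{lemma}

The dynamical version of this estimate passes to tensor products, so it also holds for $L_3$. Put $c_*=1+2\sum_i|\omega_i|$.

\begin{lemma}
\label{transport}
Let $L=L_1$, $L_2$ or $L_3$, let $M_0$ be given, and let $s$ and $b$ be large enough. Let $N_0\leq\rho\leq N^2$. Let $g$ have degree $\rho$ and coefficients in the spectral subspace $\{\sH\leq c_*\rho\}$. Then there is a function $\tilde g$, linear in $g$, such that
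$$
\|\tilde g-g\|\lesssim\rho^{-1/6}\|g\|\ ,\qquad\|(1-\pi)e^{-\im tL}\tilde g\|\leq\rho^{-M_0}\|g\|\quad\text{for }|t|\leq\rho^{M_0}\ .
$$
Here $\pi$ projects on the modes at distance at most $2\rho^{9/10}$ from the Fourier support of $g$.
\end{lemma}

\begin{definition}
A linear operator $\cL$ is solvable if there is $a'$ such that, for all $C$ and $M$, there is $C'$ with the following property. If $b$ is large and $\epsilon$ is small, there is a linear map $G$, from functions of degree $CN$ to functions of degree $C'N$, with
$$
|Gg|_0\leq N^{a'}|g|_0\ ,\qquad|\cL Gg-g|_0\leq N^{-M}|g|_0\ .
$$
The constants $a'$ and $C'$ must not depend on $a,C_1,b,\epsilon,\alpha,N$.
\end{definition}

\begin{remark}
\label{rules}
Call negligible a quantity of size $O(N^{c-b})$, with $c$ independent of $b$. The functions $u$, $W$, $U^{\pm1}$, $S^{\pm1}$ and $\sP$ differ negligibly from their truncations of degree $N$. We use this tacitly to keep all degrees $O(N)$. It gives three rules.
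\begin{itemize}
\item[(a)] Solvability is not affected by negligible changes of $\cL$, or by composition with $\Gamma^{\pm1}$, $U^{\pm1}$, $S^{\pm1}$.
\item[(b)] It is enough to achieve, for every $C$, a relative error $O(N^{-c})$ with some fixed $c>0$. Indeed one can apply the construction to the error a finite number of times. This may also be done in the $L^2(\T^n)$ norm, which differs from $|\cdot|_0$ by at most a factor $O(N^{n/2})$.
\item[(c)] A finite triangular system is solvable if its diagonal entries are solvable and its other entries are bounded and raise the degree by $O(N)$.
\end{itemize}
\end{remark}

\begin{lemma}
\label{Lsolv}
If $s$ is large enough, then $L_1$, $L_2$ and $L_3$ are solvable.
\end{lemma}

\subsection{The inversion theorem and end of the proof of Theorem \ref{main}}

We now fix $s$ as in Lemma \ref{Lsolv}.

\begin{theorem}
\label{inversion}
Let $\alpha\in\cC_\epsilon$, $p=(\alpha,\beta(\alpha))$ and $N\geq N_0$, and assume \eqref{hyp}. Then $F'(p,z_\infty(p))$ is solvable.
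\end{theorem}

\begin{proof}
Since $F^{(1)}$ does not depend on $(X,B)$, by rule (c) it is enough to treat $\partial_{(X,B)}F^{(2)}$ and $\partial_vF^{(1)}$.

{\it Step 1: the matrix $B_0$.} Let $\bu=(u,\bar u)$. For any derivative $\partial$ with respect to $\theta$ or $p$,
\begin{equation}
\label{du}
K\partial\bu=(\partial\cE,-\partial\bar\cE)+(\partial\omega\cdot D)\bu\ .
\end{equation}
Along $\beta=\beta(\alpha)$ one has $\cE=F_\infty^{(1)}$. So, by \eqref{hyp} and up to negligible errors, $K$ annihilates the $n$ functions $\partial_{\theta_i}\bu$ and maps the $n$ total derivatives $d\bu/d\alpha_i$ into their span.

Let $Q$ be the orthogonal projection on the constant functions with values in $\fh_0$. By \eqref{conj}, $Q\Phi^{-1}K-B_0Q\Phi^{-1}$ is negligible. The images under $Q\Phi^{-1}$ of the above $2n$ functions are $O(\epsilon^{1-\iota})$ close to $\im\alpha_i(\varphi_i,-\varphi_i)$ and $(\varphi_i,\varphi_i)$. Hence they form a basis of $\fh_0$, with uniform bounds. It follows that $B_0$ differs negligibly from a matrix with square zero. In the rest of this proof we replace $B_0$ by that matrix, which is strictly triangular in some orthonormal basis.

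{\it Step 2: the second component.} Write the variations as $\delta X=USYS^{-1}$ and $\delta B=SB'S^{-1}$. By \eqref{F2} and \eqref{conj}, the variation of $F^{(2)}$ is
$$
US\big([\cK,Y]-B'\big)S^{-1}
$$
up to a negligible operator applied to $Y$. We solve $[\cK,Y]-B'=Z$ block by block.

The blocks $Z_{++}$, $Z_{--}$ and the average of $Z_{00}$ are absorbed by $B'$. For the rest of $Z_{00}$ the operator is $[B_0,\,\cdot\,]-\oD$, which is solvable by \eqref{dio} and rule (c). On the blocks $(+,0)$ and $(-,0)$ we find $L_1Y-YB_0$ and $-\bar L_2Y-YB_0$. These are solvable by Lemma \ref{Lsolv} and rule (c).

On the block $(+,-)$ the equation is $A_+Y+YA_--\oD Y=Z$, with $Z$ only bounded. Put
$$
Y_1=\int_0^{N^{-2}}e^{-tH}Ze^{-tH}dt\ ,\qquad Z_1=e^{-H/N^2}Ze^{-H/N^2}\ .
$$
Then $HY_1+Y_1H=Z-Z_1$, and the other terms of the equation applied to $Y_1$ are $O(N^{-1}|Z|_0)$. By \eqref{weyl}, $Z_1$ is $O(N^d|Z|_0)$ in Hilbert--Schmidt norm, so we can use the solvability of $L_3$ for it. This gives a relative error $O(N^{-1})$, and rule (b) applies.

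The three remaining blocks are obtained by taking adjoints. In every case the equation itself bounds $[\Lambda,Y]$, so $Y$ is polynomially bounded in $\mathfrak A$.

{\it Step 3: the first component, with coefficients in $L^2$.} Put $\mathbf\Pi=1-\Gamma Q\Gamma^{-1}$. Given $g=\Pi g$, let $\mathbf g=(g,-\bar g)$. Since $US$ is close to the identity, there is $\mathbf c\in\ker\mathbf\Pi$, of size $O(|g|_0)$, such that $Q\Phi^{-1}(\mathbf g+\mathbf c)=0$. By \eqref{dio}, Step 1 and Lemma \ref{Lsolv}, $\cK$ is solvable on $\ker Q$. We thus find $\mathbf h$ such that $K\mathbf h=\mathbf g+\mathbf c$, and hence $\mathbf\Pi K\mathbf h=\mathbf g$, to any prescribed accuracy.

By \eqref{du} and \eqref{hyp}, $\mathbf\Pi K$ is negligible on the functions $\partial_{\theta_i}\bu$ and $\partial_{\alpha_i}\bu$, where now $\beta$ is kept fixed. Their projections on $\ker\mathbf\Pi$ form a basis of that space, with uniform bounds. Subtracting a combination of them from $\mathbf h$, we can assume $\mathbf h=\mathbf\Pi\mathbf h$.

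If $\mathbf h=(h_1,h_2)$, then $h=(h_1+\bar h_2)/2$ approximately solves $\cL h=g$, where $\cL=\partial_vF^{(1)}$. We may replace its Fourier coefficients by their real parts, because those of $g$, $w_1$ and $w_2$ are real.

{\it Step 4: regularity in $x$.} On functions of degree $O(N)$ with coefficients in $\cH^j$, $0\leq j\leq s$, the operator $\cL-H$ has norm $O(N)$. Let $e=\cL h-g$. Replacing $h$ by $h-H^{-1}e$ changes $e$ into $-(\cL-H)H^{-1}e$. After $s$ such steps the error is $O(N^{s-M}|g|_0)$ in $\cH^s$, and $M$ is arbitrary. Finally, the identity $h=H^{-1}(g+e-(\cL-H)h)$, used $s+1$ times, bounds $h$ in $\cH^{s+1}$ with a further loss $O(N^{s+1})$.
\end{proof}

\noindent{\it End of the proof of Theorem \ref{main}.}
Let $a$ and $C_1$ be the constants $a'$ and $C'$ given by Theorem \ref{inversion} for $C=1$ and $M=2$. Take $b$ large, and let $\alpha\in\cC_\epsilon$.

We claim that $(p,z_m(p))$ is $N_m$-regular for all $m$. Suppose that this is known for the indices smaller than $m$. By \eqref{incr}, $z_\infty-z_m$ and its derivative in $p$ are $O(N_m^{2-b})$ in the norm $|\cdot|_2$. Together with \eqref{err}, this gives \eqref{hyp} with $N=N_m$. It also shows that $F'(p,z_m)-F'(p,z_\infty)$ is negligible. So Theorem \ref{inversion} proves the claim.

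By \eqref{err} we get $F_\infty(p)=0$, and therefore $u$ solves \eqref{E}. By Lemma \ref{newton}, $z_\infty$ is smooth in $\theta$. The equation $Hu=\oD u-f(\epsilon|u|^2)u$ then gives $u\in C^\infty(\T^n;\cH^j)$ for all $j$. Now \eqref{conj} holds with $\mathcal R=0$, and Step 1 with $N\to\infty$ gives $B_0^2=0$. This is item 3.

Put $\xi=\epsilon\alpha^2$. Since $\iota<1/2$, item 2 holds once $\epsilon$ is smaller than some $\epsilon(\kappa)$. Let $\cC$ be the union of the sets $\{\epsilon\alpha^2:\alpha\in\cC_\epsilon\}$ over $\kappa=1/2,1/3,\dots$ and over dyadic $\epsilon<\epsilon(\kappa)$. By Lemma \ref{measure}, the upper density of its complement at the origin is at most $C\kappa^2$ for every $\kappa$, with $C$ depending only on $n$. This is item 1. \qed

\medskip
\noindent{\it Proof of Theorem \ref{forced}.}
Change $\theta$ into $-\theta$. There are now no excited modes, so $\fh_0=\{0\}$, $\Pi=\Gamma=1$, $u=v$ and $p=\omega\in[1,2]^n$. There is no equation for $\beta$, and we drop the reality condition on the Fourier coefficients. The map $F$ has the properties listed after \eqref{F2}, and $W$ is again a Hermitian matrix of size $O(\epsilon)$ with entries in $\cH^{s+1}$.

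Impose (NR) on $\omega$ itself, for all $j,j'\geq1$ and with $\tau_0=n+2d+1$. By \eqref{weyl} this removes a set of measure $O(\gamma)$. On the remaining frequencies the above proof applies, with everything concerning $\fh_0$ omitted. It remains to let $\gamma\to0$ sufficiently slowly with $\epsilon$. \qed

\section{Proof of the main lemmas}
\label{proofs}

\subsection{High energies}

For large $E$ put
\begin{equation}
\label{scales}
r_E=E^{1/2l}\ ,\quad\nu=\frac{\sqrt E}{r_E}\ ,\quad R=E^\vartheta\ ,\quad\vartheta=\frac1{2l}\min\Big\{\frac1{2l+4},\,l-1\Big\}\ ,\quad\delta=\frac\vartheta{4\tau+7}\ .
\end{equation}
Thus $r_E$ is the size of the classically allowed region, and $\nu$ is the size of the spacing of the radial levels. One has $R\leq\nu$ and $R^{2l+4}\leq r_E$. Let $\Sigma_\ell$ be the spectrum of $H_0$ on the functions whose angular part is a spherical harmonic of degree $\ell\in\N=\{0,1,\dots\}$.

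\medskip
\noindent{\it Proof of Lemma \ref{barrier}.}
We decompose functions according to the {\it sites} $(k,\ell)\in\Z^n\times\N$, and use the maximum distance between sites. For a set $\mathsf X$ of sites, $\pi_{\mathsf X}$ denotes the corresponding projection. Put $e_k=|\sigma+\omega\cdot k|$. Call a site {\it singular} if
$$
|k|\leq E^{2/3}\ ,\qquad\ell\leq E^{1/2+\delta}\ ,\qquad\dist(e_k,\Sigma_\ell)\leq1/R\ .
$$

{\it Step 1: chains of singular sites are straight.} Consider a sequence of distinct singular sites with steps of length at most $2E^{2\delta}$. Let $\Theta$ be the function of Lemma \ref{phase}. At each site of the chain, $\Theta(e_k,\ell)$ is within $O(1/R\nu)$ of an integer. In one step $\Theta$ changes by $O(E^{3\delta}/R)=o(1)$, so this integer is constant along the chain.

By Taylor's formula, a step $(\Delta k,\Delta\ell)$ from a given site to either of its neighbors in the chain satisfies
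$$
|\omega\cdot\Delta k+c\,\Delta\ell|\lesssim E^{4\delta}/R\ ,
$$
where $c=\pm\partial_\ell\Theta/\partial_e\Theta$ depends only on the given site. By \eqref{dio}, this forces $\Delta\ell\neq0$. If $(\Delta k',\Delta\ell')$ is the step to the other neighbor, then
$$
|\omega\cdot(\Delta\ell'\,\Delta k-\Delta\ell\,\Delta k')|\lesssim E^{6\delta}/R=E^{-(4\tau+1)\delta}\ .
$$
The integer vector in parentheses has length at most $8E^{4\delta}$, so it vanishes by \eqref{dio}. Hence the slope $\Delta k/\Delta\ell$ is constant along the chain. Since $0\leq\ell\leq E^{1/2+\delta}$, the index $k$ varies by at most $2E^{1/2+3\delta}=o(E^{2/3})$.

{\it Step 2: nonsingular sites.} Let $w=\jap x^{-2m}$, where $m$ is an integer with $4m\delta\geq M+1$. Write
$$
K-\zeta=\mathcal D+wW_1w\ ,\qquad\mathcal D=JH_0-\oD-\zeta\ ,\qquad W_1=w^{-2}J(q+W)\ .
$$
Both $\mathcal D$ and $w$ preserve each site. We claim that
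\begin{equation}
\label{BS}
\|w\mathcal D^{-1}w\|\lesssim1/R\quad\text{on every nonsingular site with }|k|\leq E^{2/3}\ .
\end{equation}
On one of the two components $\mathcal D^{-1}$ is $O(1/E)$. On the other, the spectrum of $H_0$ at distance more than $\nu$ from $e_k$ contributes at most $1/\nu$. Let $\mathsf p$ be the projection on the rest of the spectrum.

If $\ell\leq E^{1/2+\delta}$, its contribution is at most $R\|w\mathsf p\|^2\lesssim R/r_E$, by Lemma \ref{local}. If $\ell>E^{1/2+\delta}$ and $y=\mathsf py$, we use the Laplacian $\Delta_S$ of the sphere:
$$
\ell^{2m}\|wy\|\leq\|w\Delta_S^my\|\lesssim\|y\|_{H^{2m}}\lesssim E^m\|y\|\ .
$$
In this case the contribution is at most $\|w\mathsf p\|^2/|\eta|\lesssim E^{M-4m\delta}\leq1/E$. This proves \eqref{BS}.

{\it Step 3: the cutoff.} For large $s$ and $b$, the function $W_1$ has as many bounded derivatives as we wish with respect to $\theta$ and $x/|x|$. Truncate its expansion in Fourier series and spherical harmonics at degree $E^\delta$. This shows that, up to an operator of norm $O(E^{-M})$, $W_1$ only connects sites at distance at most $E^\delta$.

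Let $\mathsf S$ consist of the sites with $|k|\leq E^\delta$, together with the singular sites which can be reached from these through singular sites by steps of length at most $2E^{2\delta}$. By Step 1, $|k|=o(E^{2/3})$ on $\mathsf S$. Let $\Xi$ be the projection on the sites at distance at most $E^{2\delta}$ from $\mathsf S$, and put
$$
\mathsf X_i=\big\{(k,\ell):\ |\dist((k,\ell),\mathsf S)-E^{2\delta}|\leq iE^\delta\big\}\ .
$$
For $i<E^\delta$, the sites of $\mathsf X_i$ are nonsingular and have $E^\delta<|k|\leq E^{2/3}$. The function $\phi=w\psi$ satisfies $\phi=w\mathcal D^{-1}(K-\zeta)\psi-w\mathcal D^{-1}wW_1\phi$. So, by \eqref{BS},
$$
\|\pi_{\mathsf X_i}\phi\|\leq\tfrac12\|\pi_{\mathsf X_{i+1}}\phi\|+CE^{-M}\|\psi\|+|\eta|^{-1}\|\pi_{>E^\delta}(K-\zeta)\psi\|\ .
$$
We iterate this inequality $\lfloor E^\delta/2\rfloor$ times, starting from $i=1$. Since $[K,\Xi]\psi=w[W_1,\Xi]\phi$ has norm $\lesssim\|\pi_{\mathsf X_1}\phi\|+E^{-M}\|\psi\|$, the lemma follows. \qed

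\medskip
\noindent{\it Proof of Lemma \ref{green}(i).}
By complex conjugation it is enough to treat the blocks $\cK_\pm$ of $\cK$. Let $g=\pi_0g$ have values in $\fh_\pm$ and norm one. Put $y=(\cK_\pm-\zeta)^{-1}g$ and $\psi=\Phi y$; both are $O(E^M)$. By \eqref{conj}, $(K-\zeta)\psi=\Phi g+\mathcal Ry$. If $b$ is large, $\pi_{>E^\delta}\Phi g$ and $\mathcal R$ are $O(E^{-6M})$. Lemma \ref{barrier}, with $5M$ in place of $M$, gives
$$
\|(K-\zeta)(1-\Xi)\psi\|\lesssim E^{-4M}\ .
$$
Let $y'$ be the component of $\Phi^{-1}(1-\Xi)\psi$ in $\fh_\pm$. By \eqref{conj}, $(\cK_\pm-\zeta)y'=O(E^{-4M})$. Since $\cK_\pm$ is selfadjoint, $y'=O(E^{-3M})$. On the other hand, $y-y'$ is a component of $\Phi^{-1}\Xi\psi$, and $\Xi\psi$ has degree $E^{2/3}$. By the regularity of $\Phi^{-1}$, we get $\pi_{>E^{3/4}}(y-y')=O(E^{-3M})$. \qed

\subsection{Low energies}

\noindent{\it Proof of Lemma \ref{green}(ii).}
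If $\rho^{3M}\leq\epsilon^{-1/2}$, the resolvent identity gives the bound $\|\sP\|\eta^{-2}\leq\rho^{-M}$. Put $\chi=2n+d(n+2)+3$. It remains to deduce the statement at a scale $\rho^\chi\leq N^2$ from the statement at scale $\rho$, when $\rho^{3M\chi}>\epsilon^{-1/2}$. In particular $\rho$ is large.

For $\rho<|\sigma|\leq\rho^\chi$ we use (i) with $\chi M$ in place of $M$. So let $|\sigma|\leq\rho$, and put
$$
\eta=\pm\rho^{-M}\ ,\quad\zeta=\sigma+\im\eta\ ,\quad\zeta'=\sigma\pm\im\rho^{-\chi M}\ ,\quad\psi=(L-\zeta')^{-1}g\ ,
$$
where $g=\pi_0g$ and $\|g\|=1$. Then $\|\psi\|\leq\rho^{\chi M}$. Since $e^{-\im k\cdot\theta}Le^{\im k\cdot\theta}=L-\omega\cdot k$, the $k$-th row of the resolvent at $\sigma$ is a translate of the $0$-th row at $\sigma_k=\sigma+\omega\cdot k$. Bounds on rows follow from bounds on columns by taking adjoints. We divide the modes with $4\rho\leq|k|\leq\rho^\chi$ into three classes.

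{\it High modes.} These are the modes with $|\sigma_k|>\rho$. Since $|\sigma_k|\lesssim|k|$, statement (i) with $4\chi M$ in place of $M$ gives $\|\psi_k\|\leq\rho^{-4\chi M}$.

{\it Bad modes.} These are the modes with $|\sigma_k|\leq\rho$ and
$$
|\eta|\,\|\pi_0(L-\sigma_k-\im\eta)^{-1}\|>\rho^{-n}\ .
$$
Let $\mathsf E_k$ be the spectral projection of $L$ on the interval of center $\sigma_k$ and radius $|\eta|^{1/2}$. For large $M$ these intervals are disjoint, by \eqref{dio}. For a bad mode, $\|\pi_0\mathsf E_k\|\geq\rho^{-n}-|\eta|^{1/2}$. Moreover $H\pi_0=\pi_0(L-\sP)$, so $\|H\pi_0\mathsf E_k\|\leq2\rho$.

Let $\mathsf p$ be the projection on the constant functions with values in $\{H\leq\rho^{n+2}\}$. We obtain $\|\mathsf p\mathsf E_k\|\geq\rho^{-n}/2$ for every bad mode. Since
$$
\sum_k\|\mathsf p\mathsf E_k\|^2_{HS}\leq{\rm rank}\,\mathsf p\lesssim\rho^{d(n+2)}\ ,
$$
the number of bad modes is $O(\rho^{\chi-3})$.

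{\it Good modes.} For any other $k$, let $\pi$ project on the modes $|k'-k|\leq2\rho$. Then
$$
\psi_k=\pi_k(L-\zeta)^{-1}\big([\sP,\pi]\psi+(\zeta'-\zeta)\pi\psi\big)\ .
$$
Replace $\sP$ by its truncation of degree $\rho$, which differs from it by at most $\rho^{2-b}$. Then $[\sP,\pi]\psi$ is supported in $|k'-k|>\rho$, and depends only on the $\psi_{k'}$ with $|k'-k|\leq3\rho$. We estimate this term by the statement at scale $\rho$. For the other term we use that $k$ is not bad and that $|\zeta'-\zeta|\leq|\eta|$. Since $(\rho^{-M}+\rho^{-n})(7\rho)^{n/2}\leq1/2$, for large $b$ we get
\begin{equation}
\label{max}
\|\psi_k\|\leq\tfrac12\max_{|k'-k|\leq3\rho}\|\psi_{k'}\|+\rho^{-4\chi M}\ .
\end{equation}
This inequality also holds for the high modes.

By the count of the bad modes, the region $4\rho\leq|k|\leq\rho^\chi$ contains a shell $\big||k|-\rho_1\big|\leq\rho^2$ without bad modes. Iterating \eqref{max} $\lfloor\rho/4\rfloor$ times, we get $\|\psi_k\|\leq3\rho^{-4\chi M}$ for $\big||k|-\rho_1\big|\leq\rho$. Hence $(L-\zeta')\pi_{>\rho_1}\psi=[\sP,\pi_{>\rho_1}]\psi$ has norm at most $\rho^{-2\chi M}$. Since $L$ is selfadjoint, $\|\pi_{>\rho_1}\psi\|\leq\rho^{-\chi M}$. \qed

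\subsection{Time averages}

\noindent{\it Proof of Lemma \ref{transport}.}
By the method of characteristics, $(e^{-\im tL}g)(\theta)=\cU(t,\theta)g(\theta+\omega t)$, with $\cU(t,\theta)$ unitary. The operators $\cU_i$ corresponding to the $L_i$ satisfy $\cU_3=\cU_1\otimes\cU_2$.

Let first $L=L_1$ or $L_2$. For $\phi\in\fh$, seen as a constant function, define
$$
\cV(t,\theta)\phi=\big(e^{-\im tL}e^{-(L/\rho^{7/6})^2}\phi\big)(\theta)\ .
$$
This is the average of $\cU(t+\rho^{-7/6}t',\theta)\phi$ over a Gaussian variable $t'$, so $\|\cV\|\leq1$. Duhamel's formula gives $\|(\cU(t,\theta)-1)\phi\|\lesssim|t|\,\|H\phi\|$. Hence
\begin{equation}
\label{V1}
\cV(t,\theta)=\cU(t,\theta)\cV(0,\theta+\omega t)\ ,\qquad\|\cV(0,\theta)-1\|\lesssim\rho^{-1/6}\ \text{ on }\{\sH\leq c_*\rho\}\ .
\end{equation}

Let $|t|\leq\rho^{M/2}$. Write $\cV(t,\cdot)\phi$ as a Cauchy integral of the resolvent over the two lines $\eta=\pm\rho^{-M/2}$. For $|\sigma|\leq\rho^{1/2}$ we use Lemma \ref{green}(ii) at scale $\rho^{1/2}$. For $\rho^{1/2}\leq|\sigma|\leq\rho^{6/5}$ we use Lemma \ref{green}(i). For larger $|\sigma|$ the Gaussian factor makes the integral smaller than any power of $\rho$. We obtain
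\begin{equation}
\label{V2}
\|\pi_{>\rho^{9/10}}\cV(t,\cdot)\phi\|\lesssim\rho^{2-M/2}\|\phi\|\ .
\end{equation}

For $L_3$ put $\cV_3=\cV_1\otimes\cV_2$, which again satisfies \eqref{V1}. Given unit vectors $\phi_1,\phi_2$, let $y_i=\cV_i(t,\cdot)\phi_i$ and $y_i'=\pi_{\leq\rho^{9/10}}y_i$. Then
$$
y_1\otimes y_2-y_1'\otimes y_2'=(y_1-y_1')\otimes y_2+y_1'\otimes(y_2-y_2')\ .
$$
Pointwise in $\theta$ one has $\|y_2\|\leq1$ and $\|y_1'\|\leq\rho^n$. So \eqref{V2} holds for $\cV_3$ on product vectors, with $2\rho^{9/10}$ on the left and an extra factor $\rho^n$ on the right.

In all three cases put $\tilde g(\theta)=\cV(0,\theta)g(\theta)$. The first claim follows from \eqref{V1}, which also gives $e^{-\im tL}\tilde g=\cV(t,\theta)g(\theta+\omega t)$. Expand $g$ in Fourier modes and in the eigenfunctions $\varphi_j$, or in their tensor products. There are $O(\rho^{n+2d})$ terms, so the second claim follows by taking $M$ large. \qed

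\medskip
\noindent{\it Proof of Lemma \ref{Lsolv}.}
We use Lemma \ref{transport} with $M_0=\tau+n+3$. This determines $s$.

Let $N_0\leq\rho\leq N^2$ and $1\leq T\leq\rho^{M_0-1}$, and let $g$ have degree $\rho$. Split $g=g'+g''$, where $g'$ is the part in $\{\sH\leq c_*\rho\}$, and put
$$
h=(\sH-\oD)^{-1}g''+\im\int_0^T\Big(1-\frac tT\Big)e^{-\im tL}\tilde g'\,dt\ ,\qquad\psi=\frac1T\int_0^Te^{-\im tL}\tilde g'\,dt\ .
$$
The first term of $h$ is $O(\|g\|/\rho)$. Integration by parts gives $Lh=g-\psi+O(\rho^{-1/6}\|g\|)$ and $\|L\psi\|\lesssim\|g\|/T$.

Let $\pi$ project on the modes at distance at most $3\rho^{9/10}$ from the Fourier support of $g$. By Lemma \ref{transport} and \eqref{L}, the functions $(1-\pi)\psi$, $[\sP,\pi]\psi$ and $T^{-1}[\sP,\pi]h$ are $O(\rho^{-M_0}\|g\|)$. Therefore
\begin{equation}
\label{star}
\|L\pi h-g+\pi\psi\|\lesssim\rho^{-1/6}\|g\|\ ,\qquad\|\pi h\|\lesssim T\|g\|\ ,\qquad\|L\pi\psi\|\lesssim\|g\|/T\ .
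\end{equation}
We apply this twice.

First let $\rho=2^ik_*$, $i\geq1$, let $g$ be supported in $\rho/2<|k|\leq\rho$, and take $T=\rho^{\tau+n+1}$. If $g$ has a single mode $k$, then $\pi\psi$ is supported in $|k'-k|\leq|k|/2$. Definition \ref{cantor} then gives $\|\psi\|\lesssim\rho^{-n-1}\|g\|$. By linearity, $\|\psi\|\lesssim\|g\|/\rho$ for every $g$ supported in the shell. Thus $g\mapsto\pi h$ inverts $L$ on such functions with relative error $O(\rho^{-1/6})$.

On the modes $|k|\leq k_*$ we use $(\sH-\oD)^{-1}$ instead. By (NR), its relative error is $O(\epsilon^{1-\iota}k_*^{\tau_0})=O(\epsilon^{1/2})$. The sum of all these errors is less than $1/2$. So, for every $1\leq\rho\leq N^{3/2}$, we have a map $G$ on the functions of degree $\rho$ with $\|G\|\lesssim\rho^{\tau+n+1}$ and $\|LG-1\|\leq1/2$. For $y\in D(L)$ of degree $\rho$ it follows that $\|y\|^2\leq2|\langle Ly,Gy\rangle|$, and hence
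\begin{equation}
\label{lower}
\|y\|\lesssim\rho^{\tau+n+1}\|Ly\|\ .
\end{equation}

Now let $g$ be any function of degree $\rho=CN$, $C\geq1$, and take $T=\rho^{\tau+n+2}$. By \eqref{star} and \eqref{lower}, $\|\pi\psi\|\lesssim\|g\|/\rho$. So $\pi h$ has degree $2\rho$ and solves the equation with relative error $O(N^{-1/6})$. Rule (b) of Remark \ref{rules} concludes the proof. \qed

\appendix

\section{Some technical lemmas}

We use the notation \eqref{scales}. Let $\phi_0:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0\leq t\leq1$ put
$$
V_t=\big(1-t\phi_0(|x|/R)\big)V\ .
$$
The first lemma is a stationary form of the local smoothing estimate, cf. \cite{YZ04}.

\begin{lemma}
\label{local}
Let $E/4\leq e\leq4E$, and let $y\in\cS$ satisfy $\|y\|=1$ and $\|(-\Delta+V_t-e)y\|\leq\nu$. Then $\int\jap x^{-3}|y|^2\lesssim1/r_E$.
\end{lemma}

\begin{proof}
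Put $g=(-\Delta+V_t-e)y$. Testing with $y$ gives $\|\nabla y\|^2+\|\jap x^ly\|^2\lesssim E$. By H\"older's inequality, $\int\jap x^{2l-1}|y|^2\lesssim E/r_E$. We use the identity
$$
2\,{\rm Re}\big\langle g,\,2\nabla\jap x\cdot\nabla y+(\Delta\jap x)y\big\rangle=\int4\nabla^2\jap x(\nabla y,\nabla\bar y)-\big(\Delta^2\jap x+2\nabla\jap x\cdot\nabla V_t\big)|y|^2\ .
$$
The left hand side is $O(\nu\sqrt E)=O(E/r_E)$. Since $\nabla^2\jap x\geq\jap x^{-3}$ and $|\nabla V_t|\lesssim\jap x^{2l-1}$, we get $\int\jap x^{-3}|\nabla y|^2\lesssim E/r_E$. Testing the equation with $\jap x^{-3}y$ now gives $e\int\jap x^{-3}|y|^2\lesssim E/r_E$.
\end{proof}

The second lemma is a Bohr--Sommerfeld rule which is uniform in the angular momentum.

\begin{lemma}
\label{phase}
For large $E$ there is a smooth function $\Theta(e,\ell)$ on $[E/4,4E]\times[0,E^{1/2+\delta}]$ such that
\begin{equation}
\label{Theta}
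\frac1\nu\lesssim\partial_e\Theta\lesssim\frac1\nu\ ,\qquad|\partial_\ell\Theta|\lesssim\frac{E^\delta}R\ ,\qquad|\nabla^2\Theta|\lesssim\frac1{R\nu}\ .
\end{equation}
If $\ell\leq E^{1/2+\delta}$ is an integer and $e\in\Sigma_\ell\cap[E/3,3E]$, then $\dist(\Theta(e,\ell),\Z)\lesssim1/(R\nu)$.
\end{lemma}

We use two classical facts on real solutions, see \cite[Ch. 6, \S2 and Ch. 11, \S3]{O74}. In both, the asymptotic formula holds together with the corresponding one for the derivative.
\begin{itemize}
\item[(LG)] Suppose that $P>0$ on an interval and that $\mathsf v=\int|P^{-1/4}(P^{-1/4})''|\leq1$. Then every solution of $y''+Py=0$ is a multiple of $P^{-1/4}(\cos\phi+O(\mathsf v))$, where $\phi$ is a primitive of $\sqrt P$. The error can be made to vanish at a prescribed endpoint.
\item[(TP)] Suppose that $P$ is positive to the left of a simple zero $r_+$ and negative to the right of it. Then, at a fixed distance to the left of $r_+$, a square integrable solution of $\hbar^2y''+Py=0$ is a multiple of $P^{-1/4}\big(\cos(\hbar^{-1}\int_r^{r_+}\sqrt P-\pi/4)+O(\hbar)\big)$. This is uniform for such $P$ in compact subsets of $C^\infty_{loc}$.
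\end{itemize}

\begin{proof}
By Lemma \ref{local} and first order perturbation theory, the eigenvalues of $-\Delta+V_t$ in the sector $\ell$ which lie in $[E/4,4E]$ move with speed $O(R^{2l+3}/r_E)=O(1/R)$. In view of \eqref{Theta}, it is thus enough to prove the last statement for the potential $V_1$, which vanishes for $r\leq R$.

With $\mu=\ell+d/2-1$, the radial equation is $y''+Py=0$, where
$$
P=P_0-V_1\ ,\qquad P_0=e-\frac{\mu^2-1/4}{r^2}\ .
$$
Note that $\mu^2/R^2=o(E)$. By \eqref{V}, $P$ has a single zero $r_+$ in $[R,\infty)$, and $r_+$ is comparable to $r_E$. Define
\begin{equation}
\label{defTheta}
\frac\pi4\Theta=\sqrt e\,R-\int_R^\infty\big(\sqrt{P_0}-\sqrt e\big)dr+\int_R^{r_+}\sqrt P\,dr\ .
\end{equation}

For $r\leq R$, an eigenfunction is a multiple of $\sqrt r\,J_\mu(\sqrt e\,r)$, where $J_\mu$ is the Bessel function. This function solves $y''+P_0y=0$ on the whole half line, and behaves at infinity like a multiple of $\cos(\sqrt e\,r-\mu\pi/2-\pi/4)$.

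Apply (LG) to $P_0$ on $[R,\infty)$, and then to $P$ on $[R,r_E/4]$. On these intervals the two functions are comparable to $E$, and their $j$-th derivatives are $O(E/r^j)$. Hence $\mathsf v\lesssim E^{-1/2}$. At $r=r_E/4$ the phase of the eigenfunction is therefore
$$
\frac\pi4\Theta-\int_r^{r_+}\sqrt P-\frac{\mu\pi}2-\frac\pi4+O(E^{-1/2})\ .
$$
For larger $r$ we rescale the variable by $r_E$ and apply (TP) with $\hbar=1/(r_E\sqrt E)$. Comparing the two phases, we get $\Theta-2\mu-2\in4\Z+O(E^{-1/2})$. Since $2\mu$ is an integer and $E^{-1/2}\leq1/(R\nu)$, this is the required bound.

It remains to prove \eqref{Theta}. Split the last integral of \eqref{defTheta} at $r_E/4$. Since the turning point is simple, the outer part has the form
$$
r_E\sqrt E\ \mathsf F\Big(\frac eE,\frac{\mu^2-1/4}{r_E^2E}\Big)\ ,
$$
where $\mathsf F$ is bounded in $C^2$ and increasing in its first argument. In the other terms we differentiate under the integral sign. We find that $\partial_e\Theta$ is comparable to $r_E/\sqrt E=1/\nu$, and that
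$$
|\partial_\ell\Theta|\lesssim\frac{\mu}{R\sqrt E}\ ,\qquad|\partial_\ell^2\Theta|\lesssim\frac1{R\sqrt E}\ ,\qquad|\partial_e\partial_\ell\Theta|+|\partial_e^2\Theta|\lesssim\frac1E\ .
$$
These bounds imply \eqref{Theta}.
\end{proof}

\section{Proof of Corollary \ref{generic}}
\label{gen}

We regard $q$ as an element of the real Banach space $C_0(\R^d)$, and we order the eigenvalues increasingly. Let $\mathcal O_m$ be the open set where the first $m$ eigenvalues are simple. On $\mathcal O_m$ the functions $\lambda_j$ and $\int\varphi_i^2\varphi_j^2$, $i,j\leq m$, are analytic, and $d\lambda_j=\varphi_j^2$.

{\it Null sets.} Let $\mathsf F$ be analytic on a connected open set and not identically zero. At each of its zeros, some derivative of finite order in the directions $q_1,q_2,\dots$ is nonzero. So the zero set is covered by countably many sets of the form $\{\mathsf G=0,\ \partial_{\varsigma_i}\mathsf G\neq0\}$. By Fubini's theorem it has probability zero.

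{\it The set $\mathcal O_m$ is connected and has probability one.} This is the usual codimension two argument, cf. \cite{T99}. Near a potential with a multiple eigenvalue, the nearby eigenvalues are those of an analytic real symmetric matrix $\mathsf M(q)$. At that potential $d\mathsf M_{ij}=\phi_i\phi_j$, where the $\phi_i$ are an orthonormal basis of the eigenspace. Where the multiplicity persists, one has
$$
\mathsf M_{12}=0\ ,\qquad\mathsf M_{11}=\mathsf M_{22}\ .
$$
A nontrivial combination of $\phi_1\phi_2$ and $\phi_1^2-\phi_2^2$ is a product of two nonzero eigenfunctions. By unique continuation it is not zero, so the two equations are independent.

The complement of $\mathcal O_m$ is therefore covered by countably many analytic submanifolds of codimension two, and has probability zero. By the Sard--Smale theorem, a generic translate of a given segment misses these submanifolds. So $\mathcal O_m$ is connected.

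{\it Condition {\rm(T)}.} Choose $w\in C_c^\infty$, $w\leq0$, such that $-\Delta+w$ has a negative eigenvalue. Take distinct points $x_j$ and distinct numbers $c_j$ close to $1$, and consider
$$
q=t^2\sum_{j\leq m}c_j\,w(t(x-x_j))\ .
$$
For large $t$ the first $m$ eigenvalues are simple. After rescaling around the points $x_j$, the corresponding eigenfunctions converge in $L^2\cap L^4$ to the ground states of the operators $-\Delta+c_jw$. Hence the matrix $t^{-d}\int\varphi_i^2\varphi_j^2$ tends to a positive diagonal matrix.

So the Gram determinant of $\varphi_1^2,\dots,\varphi_m^2$, and the determinant of $\cM$ for each subset of the first $m$ modes, do not vanish identically on $\mathcal O_m$. Almost surely, then, all the $\varphi_j^2$ are linearly independent and (T) holds for every finite set of modes.

{\it Condition {\rm(NR)}.} Fix a finite set of modes and a potential with simple spectrum and independent $\varphi_j^2$. There are $n$ of the variables $\varsigma_i$ with respect to which the Jacobian of $\bar\omega$ is invertible there. All the eigenvalues are Lipschitz in $q$ with constant one.

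Consequently, in a fixed neighborhood and for all large $|k|$, each divisor in (NR) is monotone with slope at least one in one of these variables. The probability, within the neighborhood, that its modulus is less than $|k|^{-\tau_0}$ is $O(|k|^{-\tau_0})$. By \eqref{weyl}, only $O(|k|^{2d})$ divisors are relevant for each $k$. For $\tau_0>n+2d$, the Borel--Cantelli lemma shows that almost surely this happens for finitely many $k$ only.

Finally, each divisor has a nonzero differential, so almost surely none of them vanishes. This gives (NR) for some $\gamma>0$. Countably many neighborhoods and sets of modes are involved, and the corollary follows from Theorem \ref{main}. \qed

\end{document}
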